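\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}\newcommand{\tO}{\tilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\rem}{\mathbin{\mathrm{rem}}}
\newcommand{\lc}{\operatorname{lc}}

\title{Root Isolation in Almost Linear Time\\ with Algebraic Coefficients or Multiple Roots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Becker, Sagraloff, Sharma and Yap isolate the complex roots of a square-free
polynomial of degree $n$ with $\tau$-bit integer coefficients in $\tO(n^3+n^2\tau)$
bit operations. Pan's record for this problem is $\tO(n^2\tau)$. We give
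deterministic algorithms that are almost linear in the input size, in two more
general settings.

First, the coefficients may be algebraic numbers, given by a tower of fixed height
and arbitrary degrees. We isolate the roots of all conjugates of the polynomial in
$O(N^{1+\eps})$ bit operations, where $N$ is the total input size. Second, for
integer coefficients we drop the assumption of square-freeness: all distinct roots
and their multiplicities are found in $O((n\tau)^{1+\eps})$ bit operations, whatever
the relative size of $n$ and $\tau$.

Both results use a subdivision algorithm for arbitrary complex polynomials that asks
only for values and charges each root for its own precision. Multiple roots are
recognized by a $p$-adic method that does not need a lucky prime.
\end{abstract}

\section{Introduction}

To isolate the roots of a polynomial is to enclose them in disjoint disks, one for
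each root. Algorithms for this task are usually compared on the \emph{benchmark
problem}, in which the polynomial is square-free, has degree $n$, and has integer
coefficients of $\tau$ bits. Pan's factorization method \cite{Pan} solves it in
$\tO(n^2\tau)$ bit operations. Becker, Sagraloff, Sharma and Yap \cite{BSSY} reached
$\tO(n^3+n^2\tau)$ by subdivision. Their main theorem covers square-free polynomials
with arbitrary complex coefficients, and its bound is $n$ times a sum, over the
roots, of the precision that each root requires.

Three things are left open by that theorem. The input and the output of the
benchmark problem have only $\tO(n\tau)$ bits, so a factor $n$ is unaccounted for.
For algebraic coefficients, which arise in cylindrical algebraic decomposition, the
cost of approximating the coefficients is not counted, and it can exceed the cost of
the isolation. Finally, multiple roots are excluded. This paper addresses all three.

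\subsection{Overview of the Algorithm and Main Results}

Let $F_i\in\ZZ[x_1,\dots,x_i]$, for $1\le i\le r$, have degree at most $n_j$ in
$x_j$ and coefficients of at most $\tau$ bits. Let $Z_i\subset\CC^i$ be the set of
common zeros of $F_1,\dots,F_i$, and let $Z_0$ be a point. We call the system
\emph{regular} if, for all $i$ and all $\alpha\in Z_{i-1}$, the polynomial
$F_i(\alpha,x)$ is square-free of degree $n_i\ge1$. Thus $F_r(\alpha,x)$ runs through
the conjugates of a polynomial with algebraic coefficients. No irreducibility or
monicity is assumed.

\begin{theorem}\label{thm:alg}
Fix $r\ge1$ and $\eps>0$. Given a regular system, a deterministic algorithm computes
isolating disks of radius at most $2^{-\tau}$ for the roots of all polynomials
$F_i(\alpha,x)$, $\alpha\in Z_{i-1}$, in $O(N^{1+\eps})$ bit operations, where
$N=n_1\cdots n_r\tau$.
\end{theorem}

\begin{theorem}\label{thm:mult}
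Fix $\eps>0$. Given any $F\in\ZZ[x]$ of degree $n\ge1$ with coefficients of at most
$\tau$ bits, a deterministic algorithm computes isolating disks of radius at most
$2^{-\tau}$ for the distinct roots of $F$, together with their multiplicities, in
$O((n\tau)^{1+\eps})$ bit operations.
\end{theorem}

In both cases the bound is the input size raised to the power $1+\eps$. Disks of
radius $2^{-\kappa}$ are obtained on replacing $\tau$ by $\tau+\kappa$. We count bit
operations on a random access machine with logarithmic cost.

The two theorems rest on a result for arbitrary complex polynomials. Let
$F=\sum_{j\le n}a_jx^j\in\CC[x]$, and let an integer $\tau\ge2+\log n$ be given with
\begin{equation}\label{eq:F}
\textstyle\sum_j|a_j|\le2^\tau,\qquad |a_n|\ge2^{-\tau},\qquad
\max(|a_0|,|a_1|)\ge2^{-\tau}.
\end{equation}
Let $z_i$ be the distinct roots, $m_i$ their multiplicities, and $\sigma_i$ the
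distance from $z_i$ to the nearest other root. Put
\[
W=F\cdot\sum_i\frac1{x-z_i},\qquad
\lambda_i=\log^+\frac{\max(1,|z_i|)^n}{|F^{(m_i)}(z_i)/m_i!|},\qquad
\Lambda=n\tau+\sum_im_i\lambda_i .
\]
For square-free $F$ we have $W=F'$. A \emph{request of weight $\mu\ge\tau$} names a
dyadic point $\xi$ of $O(\mu)$ bits with $n\log^+|\xi|\le2\mu$. It is answered by
$F(\xi)$, $F'(\xi)$ and $W(\xi)$ with absolute error $2^{-\mu}$. Requests may also be
made for $F^*=x^nF(1/x)$, with the polynomial $W$ that belongs to $F^*$.

\begin{theorem}\label{thm:values}
The algorithm \textsc{Isolate} returns each $m_i$ and a disk around each $z_i$ of
radius at most $2^{-\tau}\min(1,\sigma_i)/100$. The total weight of its requests and
the number of its other bit operations are $\tO(\Lambda)$.
\end{theorem}

This bound has the shape of the one in \cite{BSSY}, without the leading factor $n$.
The algorithm covers the unit disk by squares on which $F$ is close to a polynomial
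of low degree. In each square it refines the factor formed by the unresolved roots,
doubles the precision, and drops a root once it is resolved. Refining a factor takes
only a constant number of values per root.

For exact inputs, a request of weight $\mu$ can be answered in time $\mu N^{\eps}$,
because the coefficients are short even if the point is long. What remains for
Theorem~\ref{thm:mult} is to find $W$. We never form the square-free part of $F$,
whose coefficients can be much longer than those of $F$. We compute $\gcd(F,F')$
only $p$-adically, at one small prime $p$ which may well be unlucky.

\subsection{Related Work}

Mehlhorn, Sagraloff and Wang \cite{MSW} made Pan's method adaptive. They treat
integer polynomials with multiple roots in $\tO(n^3+n^2\tau)$ bit operations. Moroz
\cite{Moroz} isolates the roots of a square-free polynomial of condition number
$\kappa$ in $\tO(n(\tau+\log\kappa))$ bit operations; see also \cite{IM}. In the
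worst case this is again $\tO(n^2\tau)$. Feng and Nir \cite{FN} recently found the
\emph{integer} roots in nearly optimal time. Algebraic coefficients are studied in
\cite{ST,KR}. If $r=2$ and all degrees and bit sizes are at most $M$, Strzebo\'nski
and Tsigaridas \cite{ST} obtain $\tO(M^5)$ for the real roots, while
Theorem~\ref{thm:alg} gives $O(M^{3+\eps})$ for all roots. For multiple roots, the
deterministic computation of the gcd is an obstacle of its own: it costs
$\tO(n^2\tau)$ by the classical methods, and Harvey and Hittmeir \cite{HH} remark
that quasi-linear methods need randomization.

We borrow several ideas. The evaluation tables of Section~\ref{sec:eval} are those of
Kedlaya and Umans \cite{KU}; a numerical use of them appears in \cite{GHHKS}. Our
squares are an adaptive form of Moroz's hyperbolic covering. Obtaining a factor from
power sums given by a contour integral goes back to \cite{DL,Sch}. Summing the
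precision over the roots is the accounting of \cite{MSW,BSSY}. Lemma~\ref{lem:sat} is
a variant of the generalized half-gcd of Moroz and Schost \cite{MS}. The lattice
$\OO$ of Section~\ref{sec:amp} comes from the order of a binary form \cite{Nak}, and
the repeated squaring done there is akin to high-order lifting \cite{Sto}.

\subsection{Structure of the Paper and Reading Guide}

Section~\ref{sec:def} fixes notation and lists the known results that we use.
Section~\ref{sec:eval} deals with evaluation. The algorithm is given in
Section~\ref{sec:alg} and analyzed in Section~\ref{sec:compl}, which proves
Theorems~\ref{thm:values} and~\ref{thm:alg}. Section~\ref{sec:mult} proves
Theorem~\ref{thm:mult}; except for its last paragraph, it can be read directly after
Section~\ref{sec:eval}. Some technical proofs are deferred to the appendix.

\section{Definitions and Basic Tools}\label{sec:def}

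\begin{itemize}
\item Logarithms are binary, $\log^+x=\max(0,\log x)$, and $\Delta(c,\rho)$ is a
closed disk. The norm $\|f\|$ is the sum of the absolute values of the coefficients.
The letter $C$ denotes a sufficiently large absolute constant. The notation $\tO$
hides powers of the logarithms of its argument and of $n$.
\item For exact inputs of size $N$ we fix a small $\delta>0$ and a power of two $d$
with $N^\delta\le d<2N^\delta$, and we take $N$ large. We write $O^*(X)$ for
$O(d^cX)$. The exponent $c$ depends only on $r$, while the implied constant may also
depend on $\delta$. All sizes that occur are $N^{O(1)}$, so $O^*$ absorbs
polylogarithmic factors. After increasing $\tau$ by $O(\log N)$, we may assume that
$\tau\ge2+\log N$ and that the input polynomials have norm at most $2^\tau$.
\end{itemize}

We use the following facts.
\begin{enumerate}
\item[(F1)] If $f$ is monic of degree $k$ with roots in $\Delta(0,2^\Gamma)$,
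$\Gamma\ge1$, then dyadic numbers $\xi_j$ with $\|f-\prod(x-\xi_j)\|\le2^{-\mu}$ can
be computed in $\tO(k(k\Gamma+\mu))$ bit operations (\cite{Pan}; see
\cite[Theorem~2, Corollary~1]{MSW}).
\item[(F2)] Let $\mu\ge k$. For degrees $O(k)$, numbers bounded by $2^{O(\mu)}$ and
$O(k)$ points $\xi_j\in\Delta(0,2)$, the following can be computed with error
$2^{-\mu}$ in $\tO(k\mu)$ bit operations: products, Fourier transforms, values at all
$\xi_j$, the sums $\sum_jc_j\xi_j^i$ for $i\le k$, and the coefficients of
$\prod(x-\xi_j)$. The latter can also be computed from the power sums of the $\xi_j$,
given with error $2^{-\mu-Ck}$ \cite{Sch,Kir,KS}.
\item[(F3)] Multiplication and division of integers, and of polynomials over residue
rings, take softly linear time. So do Chinese remaindering, Hensel lifting, and, over
prime fields, evaluation, interpolation, extended gcds and Pad\'e approximation
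\cite{GG}.
\item[(F4)] Let $P,Q$ be monic of degree $k$, and let the roots of $P$ lie in
$\Delta(0,1)$. Suppose $P(\xi)=0$, $|P'(\xi)|\ge2^{-a}$, $a\ge0$, and
$\|P-Q\|\le2^{-\mu}$ with $\mu\ge2a+Ck$. Then $Q$ has a root $\xi'$ with
$|\xi-\xi'|\le2^{a+k+2-\mu}$ and $|Q'(\xi')|\ge|P'(\xi)|/2$. This follows from
Rouch\'e's theorem, since $|P''|\le2^{O(k)}$ on $\Delta(0,2)$.
\item[(F5)] Let $|g|\le2^{O(\ell)}$ on $\Delta(0,1)$, and $|g(x_0)|\ge2^{-O(\ell)}$
for some $|x_0|\le1/4$. Then the polynomial $g$ has $O(\ell)$ roots $\xi$ in
$\Delta(0,1/2)$, counted with multiplicity, and $h=g/\prod(x-\xi)$ satisfies
$|\log|h||=O(\ell)$ on $\Delta(0,1/4)$. Indeed, the Blaschke factor of each such root
has modulus at most $2/3$ at $x_0$, which bounds their number. The maximum principle
bounds $h$ from above, and Harnack's inequality on $\Delta(0,1/2)$ bounds it from
below.
\end{enumerate}

\section{Evaluating at Long Points}\label{sec:eval}

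The result of this section is that, after almost linear preprocessing, a value of an
integer polynomial costs almost linear time in the precision alone. The proofs are in
Appendix~\ref{app:eval}.

Let $v$ be bounded in terms of $\delta$ and $r$, let $s$ range over
$\{0,\dots,d-1\}^v$, and write $y^s=\prod y_i^{s_i}$. An element of $\ZZ[T^{\pm1}]$
has \emph{size} $(R,\beta)$, where $R,\beta\ge1$, if its exponents lie in $[-R,R]$
and its coefficients have at most $\beta$ bits.

\begin{lemma}\label{lem:KU}
(a) Let $f=\sum f_sy^s$ have integer coefficients of $\beta$ bits. A sequence of
queries for $f(X_1,\dots,X_v)$, with the $X_i$ of size $(R,\beta)$ and $R$ depending
on the query, can be answered one at a time at total cost $O^*(d^v\beta+\sum R\beta)$.

(b) Given $j$ and $X_0,\dots,X_v$ of size $(R,\beta)$, the coefficients of $T^j$ in
all $d^v$ products $X_0X_1^{s_1}\cdots X_v^{s_v}$ can be computed at cost
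$O^*((d^v+R)\beta)$.

If the $f_s$ and the $X_i$ involve a further variable $x$ with degree at most $J$,
these costs are multiplied by $O^*(J)$.
\end{lemma}

\begin{corollary}\label{cor:eval}
Let $G\in\ZZ[x_1,\dots,x_r]$ have degree at most $n_j$ in $x_j$ and coefficients of
$O(\tau)$ bits. Apart from a total of $O^*(n_1\cdots n_r\tau)$ for preprocessing, the
following queries have the stated costs.

(a) The value $G(\xi)$ with error $2^{-\mu}$ costs $O^*(\mu')$, where
$\mu'=\mu+\tau+\sum n_j\log^+|\xi_j|$. The point $\xi\in\CC^r$ is needed to $O(\mu')$
bits.

(b) For $r=1$, monic nonconstant $P$ and a prime $p\le N^{O(1)}$, the remainder of
$G$ modulo $(P,p^a)$ costs $O^*((a+\tau)\deg P)$.
\end{corollary}

\section{\textsc{Isolate}: Root Isolation from Values}\label{sec:alg}

The algorithm finds the roots of $F$ in the closed unit disk and then does the same
for $F^*$. We describe it for $F$. Until the end of Section~\ref{sec:bit},
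\emph{cost} means the weight of the requests plus the number of other bit operations.

\subsection{Tiles}

For $\ell\ge\tau$ put $\eta_\ell=\min(1,\ell/n)$. Consider the squares of the dyadic
grid that meet the unit disk and whose center $c$ and width $w$ satisfy
$|c|+32w\le1+\eta_\ell$. The maximal ones are the \emph{$\ell$-tiles}. They cover the
unit disk, and each lies in a $2\ell$-tile. The parent of a tile violates the
inequality, so $|c|+65w>1+\eta_\ell$. As $|c|\le1+w$, it follows that
\begin{equation}\label{eq:tile}
w>\eta_\ell/66,\qquad\text{and}\qquad \bigl||x|-1\bigr|\le66w\ \text{ on the tile.}
\end{equation}

To a tile we attach $f(x)=F(c+8wx)=\sum f_jx^j$. In this coordinate the tile lies in
$\Delta(0,1/8)$. On $\Delta(0,4)$ we have $|f|\le2^\tau(1+\eta_\ell)^n\le2^{3\ell}$,
so $|f_j|\le2^{3\ell}4^{-j}$. Let $\mu\ge3\ell$ and $k=\min(n+1,2\mu)$. Interpolation
at the $k$-th roots of unity then yields, at cost $\tO(k\mu)$, a polynomial $g$ with
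\begin{equation}\label{eq:taylor}
\deg g<k,\qquad\|f-g\|\le2^{-\mu}.
\end{equation}
We \emph{test} the tile by taking $\mu=3\ell$ and comparing $\|g\|$ approximately
with $2^{1-\ell}$. It is either \emph{accepted}, and then $\|f\|\ge2^{-\ell}$, or
\emph{rejected}, and then $\|f\|\le2^{2-\ell}$. For an accepted tile, some $f_j$ with
$j\le3\ell$ has modulus at least $2^{-O(\ell)}$. By Cauchy's estimate, (F5) applies
to $f$.

For a set $S$ of distinct roots of $f$, let $m(S)$ be their total multiplicity, and
put
\[
P_S=\prod_{\zeta\in S}(x-\zeta),\qquad H_S=f\Big/\prod_{\zeta\in S}(x-\zeta)^{m_\zeta}.
\]

\begin{lemma}\label{lem:start}
For an accepted $\ell$-tile put $L_0=\lceil C\ell\log(2n)\rceil$ and
$\gamma=1/(1000n)$. At cost $\tO(\ell\min(n,\ell))$ one can compute
$\rho\in[1/8,1/6]$ and a monic $\Phi$ with roots in $\Delta(0,\rho)$, such that the
set $S_0$ of roots of $f$ in $\Delta(0,\rho)$ has the following properties.
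\begin{enumerate}
\item[(a)] $\deg\Phi=m(S_0)=O(\min(n,\ell))$, and $\gamma^{m(S_0)}\ge2^{1-L_0}$.
\item[(b)] $|\Phi(\zeta)|\le2^{-4L_0}$ for $\zeta\in S_0$.
\item[(c)] $|\zeta-x|\ge\gamma\max(1,|\zeta|)$ for all other roots $\zeta$ and all
$x\in\Delta(0,\rho)$.
\item[(d)] $2^{-L_0}\le|H_{S_0}|\le2^{L_0}$ on $\Delta(0,\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $g$ as in \eqref{eq:taylor} with $\mu=5L_0$. The roots of $g+2^{-\mu}x^{2k}$ are
bounded by $2^{O(\mu/k)}$. Hence (F1) gives
$\hat g=2^{-\mu}\prod_{j\le2k}(x-\xi_j)$ with $\|f-\hat g\|\le2^{2-\mu}$. Since
$2k\le2n+2$, we can choose $\rho$ at distance at least $2\gamma$ from every
$|\xi_j|$. Let $\Phi=\prod_{|\xi_j|<\rho}(x-\xi_j)$.

Apply (F5) to $\hat g$. It shows that $|\hat g|\ge2^{-O(\ell\log(2n))}$ on the
annulus $||x|-\rho|\le\gamma$, and it gives the same bound for $|\hat g/\Phi|$ on
$\Delta(0,\rho)$. The implied constants do not depend on $C$. So $f$ has no root in
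the annulus, which gives (c), and Rouch\'e's theorem gives (a). Part (b) follows from
$|\hat g(\zeta)|\le2^{2-\mu}$. Part (d) follows from (c) and from (F5) for $f$.
\end{proof}

\subsection{Refining a Factor}

The next lemma extracts $P_S$ from values on a level curve of a polynomial that is
small exactly on $S$. Each value is requested at its own precision, and a resultant
bounds the sum of these precisions.

\begin{lemma}\label{lem:filter}
Let $S\subset S_0$. Let a monic $\Phi$ of degree $k\ge|S|\ge1$ be given by its roots,
which lie in $\Delta(0,1/2)$. Suppose that $L\ge C(k+\ell)$ and
\begin{equation}\label{eq:sep}
|\Phi(\zeta)|\le2^{-4L}\ \ (\zeta\in S),\qquad
|\Phi(\zeta)|\ge2^{-L}\max(1,|\zeta|)^k\ \ (f(\zeta)=0,\ \zeta\notin S).
\end{equation}
Then $P_S$ can be computed with error $2^{-20L}$ at cost
$\tO\bigl((k+m(S))L+\log^+(1/\Pi)\bigr)$, where $\Pi=\prod_{\Phi(\xi)=0}|H_S(\xi)|$.
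\end{lemma}

\begin{proof}
\emph{The nodes.} Factor $\Phi'/k$ by (F1) and integrate. This gives a monic $\Psi$
with $\|\Psi-\Phi\|\le2^{-5L}$ whose critical points are known. We have
$|\Psi|\le2^{1-4L}$ on $S$, and $|\Psi/\Phi-1|\le2^{-4L}$ at the other roots of $f$.
The set $\{|\Psi|\le2^{-2L}\}$ lies in the unit disk. Compute the critical values by
(F2), and choose a dyadic $\varrho\in[2^{-3L},2^{1-3L}]$ at distance at least
$\varrho/(8k)$ from their moduli.

The \emph{nodes} $x_i$ are the roots of $V=\Psi^{32}-\varrho^{32}$. The branch of
$\Psi^{-1}$ through $x_i$ is defined on the open disk of radius $\varrho/(8k)$ around
$\Psi(x_i)$, and is bounded by $1$. By Cauchy's estimate,
$|\Psi'(x_i)|\ge\varrho/(8k)$. Hence $|V'(x_i)|\ge2^{-O(L)}$, and (F1) and (F4) give
the nodes to any precision $O(L)$ at cost $\tO(kL)$.

\emph{The power sums.} Let $\phi=\sum_\zeta1/(x-\zeta)=8wW(c+8wx)/f$, where the sum
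runs over all distinct roots of $f$. For $0\le j\le k$ the residues of
$\varrho^{32}x^j\phi/V$ add up to zero, that is,
\begin{equation}\label{eq:filter}
\sum_i\frac{\varrho^{32}\phi(x_i)}{V'(x_i)}\,x_i^j
=\sum_\zeta\frac{\zeta^j}{1-(\Psi(\zeta)/\varrho)^{32}} .
\end{equation}
By \eqref{eq:sep}, the right side differs from $\sum_{\zeta\in S}\zeta^j$ by at most
$2^{-30L}$. So the case $j=0$ gives $|S|$, and (F2) gives $P_S$, once the $\phi(x_i)$
are known to a suitable precision $O(L)$.

\emph{The requests.} For every root $\zeta$ we have
$|\Psi(x_i)-\Psi(\zeta)|\ge\varrho/2$, and so $|x_i-\zeta|\ge2^{-4L}$. Near the
nodes, $\phi$, $\phi'$ and $f'/f$ are therefore bounded by $2^{O(L)}$. Thus
approximate nodes suffice, and $\phi(x_i)$ needs a request of weight
$O(L+\log^+|f(x_i)|^{-1})$, which we find by doubling. For each $\omega$ with
$\omega^{32}=\varrho^{32}$,
\[
\prod_{\Psi(x)=\omega}|f(x)|=|\lc f|^k\prod_\zeta|\Psi(\zeta)-\omega|^{m_\zeta}
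\ge\tfrac12(\varrho/2)^{m(S)}\,|\lc f|^k\prod_{\zeta\notin S}|\Phi(\zeta)|^{m_\zeta}
=\tfrac12(\varrho/2)^{m(S)}\,\Pi .
\]
Since $|f(x_i)|\le2^{3\ell}$ at every node, the weights add up to the stated bound.
\end{proof}

\subsection{The Algorithm}

\noindent\textbf{Algorithm} \textsc{Isolate}
\begin{enumerate}
\item Set $\ell=\tau$, and let $\mathcal T$ be the set of all $\ell$-tiles.
\item While $\mathcal T$ is not empty: test its tiles, and run Step~3 on the accepted
ones. Then replace $\mathcal T$ by the set of $2\ell$-tiles that contain a rejected
tile, and double $\ell$.
\item Take $\Phi$ from Lemma~\ref{lem:start}, and set $L=L_0$ and $S=S_0$. While
$\deg\Phi>0$, perform the following \emph{stage}.
\begin{enumerate}
\item By Lemma~\ref{lem:filter} and (F1), compute $\hat P=\prod(x-\xi_j)$ with
$\|\hat P-P_S\|\le2^{-19L}$.
\item Compute each $|\hat P'(\xi_j)|$ with error $2^{-2L}$. Call $\xi_j$
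\emph{settled} if the result is at least $2^{-L}$.
\item For each settled $\xi_j$, report the root $c+8w\xi_j$ with error bound
$8w\,2^{-17L}$. Its multiplicity is the integer nearest to
$2^{-2L}(f'/f)(\xi_j+2^{-2L})$.
\item Remove the reported roots from $S$. Let $\Phi$ be the product of the $x-\xi_j$
that are not settled, and double $L$.
\end{enumerate}
\item Repeat Steps 1--3 for $F^*$, invert its roots, and remove duplicates.
\end{enumerate}
The set $S$ serves only the analysis; the algorithm stores $\Phi$.

\begin{lemma}\label{lem:correct}
Condition \eqref{eq:sep} holds at every stage, and $\|\Phi-P_S\|\le2^{-8L}$ at every
stage but the first. The reports are correct. A root $\zeta$ reported at stage $L$
has distance at least $2^{-L-2}$ from all other roots of $f$. A root $\zeta\in S$
that is not reported at stage $L$ satisfies $|P_S'(\zeta)|<2^{2-L}$.
\end{lemma}

\begin{proof}
At the first stage, \eqref{eq:sep} follows from Lemma~\ref{lem:start}. Assume it at
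stage $L$. The $\xi_j$ lie in $\Delta(0,1/2)$ by Rouch\'e's theorem, so all distances
among the $\xi_j$ and the points of $S_0$ are at most $1$. By (F4), a settled $\xi_j$
is within $2^{-17L}$ of some $\zeta\in S$ with $|P_S'(\zeta)|\ge2^{-L-2}$. Distinct
settled points give distinct roots, since they are at least $2^{-L-1}$ apart. By (F4)
in the other direction, every $\zeta\in S$ with $|P'_S(\zeta)|\ge2^{2-L}$ is
reported.

A reported root has distance at least $2^{-L-2}$ from the rest of $S$. The same holds
for roots reported earlier, by induction, and for roots outside $S_0$, by
Lemma~\ref{lem:start}(c). The other roots therefore contribute at most $n2^{3-L}$ to
the number rounded in Step~3(c). So the multiplicity is correct.

Let $S_{\rm new}$ and $\Phi_{\rm new}$ be the result of Step~3(d). Dividing out the
settled factors and estimating on $|x|=1$ gives
$\|\Phi_{\rm new}-P_{S_{\rm new}}\|\le2^{-16L}$. Every root $\zeta\notin S_{\rm new}$
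satisfies
\begin{equation}\label{eq:outside}
|P_{S_{\rm new}}(\zeta)|\ge2^{-L-2}\max(1,|\zeta|)^{|S_{\rm new}|}.
\end{equation}
For $\zeta\notin S_0$ this is Lemma~\ref{lem:start}(a,c). If $\zeta$ was reported
from a set $S'$, it holds because $|P_{S_{\rm new}}(\zeta)|\ge|P_{S'}'(\zeta)|$. This
proves \eqref{eq:sep} at stage $2L$.
\end{proof}

We add two details on Step~4. The reported roots of $F^*$ have modulus between
$2^{-2\tau}$ and $2$, and $L\ge C\tau$. So, also after inversion, every report gives
a disk whose radius is a power of two and at most $2^{-\tau}\min(1,\sigma_i)/100$. To
remove duplicates, list for each disk the $O(1)$ half-open dyadic squares that meet
it and whose width is its radius. Two disks belong to the same root if and only if a
square of one contains a square of the other. Inserting the addresses of the squares
into a trie, in order of decreasing width, detects this in softly linear time.

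\section{Complexity Analysis}\label{sec:compl}

We first count the tiles, then bound the cost of the stages, and finally apply the
result to algebraic coefficients.

\subsection{Size of the Subdivision}

\begin{lemma}\label{lem:tiles}
Step~2 runs through $O(\log(2n))$ values of $\ell$, and the sum of $\ell\min(n,\ell)$
over all tested tiles is $\tO(n\tau)$. Moreover, $\sum_im_i^2=\tO(n\tau)$.
\end{lemma}

\begin{proof}
Let $u(x)=\log(2^\tau\max(1,|x|)^n/|F(x)|)\ge0$. The mean of $\log|F|$ on the circle
$|x|=\rho$ is at least $\log(|a_j|\rho^j/\binom nj)$ for every $j$. Taking
$j\in\{0,1,n\}$ and using \eqref{eq:F}, we see that the mean of $u$ is at most
$3\tau+|\log\rho|$. The same holds for $F^*$, whose function is $u(1/x)$.

By \eqref{eq:tile}, the $\ell$-tiles of width $w$ lie in an annulus of area $O(w)$.
The integral of $u$ over this annulus is $O(w\tau)$, and $u\ge\ell$ on a rejected
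tile. So $O(\tau/(\ell w))$ tiles of width $w$ are rejected, and
$O(\tau/(\ell\eta_\ell))$ $\ell$-tiles in all. The number of $\tau$-tiles is
$O(1/\eta_\tau)$. As $\ell\min(n,\ell)=n\ell\eta_\ell$, each value of $\ell$
contributes $O(n\tau)$ to the sum. No tile is rejected once
$\ell\min(n,\ell)>Cn\tau$.

Every root, or its inverse, lies in an accepted tile. The last claim now follows from
Lemma~\ref{lem:start}(a).
\end{proof}

\subsection{Bit Complexity}\label{sec:bit}

\begin{proof}[Proof of Theorem~\ref{thm:values}]
Fix an accepted tile. Let $\zeta\in S_0$ correspond to $z_i$, and put
$c_\zeta=|f^{(m_i)}(\zeta)/m_i!|$. Since $m_i=O(\ell)$ and $\log(1/w)=O(\log(2n))$,
\begin{equation}\label{eq:c}
\log^+(1/c_\zeta)\le\lambda_i+O(L_0).
\end{equation}
This also holds for $F^*$: only roots with $|z_i|\ge1/2$ occur there, and for these
the reversal increases $\lambda_i$ by at most $2m_i$. For $\zeta\in S\subset S_0$,
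the points of $S_0$ being at most $1$ apart, Lemma~\ref{lem:start}(d) gives
\begin{equation}\label{eq:c2}
c_\zeta\le|H_S(\zeta)|,\qquad c_\zeta\le2^{L_0}|P_S'(\zeta)|.
\end{equation}
By Lemma~\ref{lem:correct}, \eqref{eq:c} and \eqref{eq:c2}, the root $\zeta$ belongs
to $S$ only at stages with $L=O(L_0+\lambda_i)$. In particular, Step~3 ends after
$O(\log\Lambda)$ stages.

At the first stage, $\Pi\ge2^{-L_0m(S_0)}$ by Lemma~\ref{lem:start}(d). At a later
stage, \eqref{eq:outside} shows that $|\Phi/P_S-1|\le2^{-L}$ at all roots outside
$S$. Writing $\Pi$ as a product over these roots, we get
$\Pi\ge\frac12\prod_{\zeta\in S}|H_S(\zeta)|\ge\frac12\prod_{\zeta\in S}c_\zeta$. At
the point used in Step~3(c) we have $|f|\ge c_\zeta2^{-3Lm_i}$. Hence every stage
costs $\tO(\sum m_i(L_0+\lambda_i))$, where the sum runs over $S_0$.

By Lemma~\ref{lem:tiles}, the terms $m_iL_0$, the tests and Lemma~\ref{lem:start}
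cost $\tO(n\tau)$ over all tiles. For given $\ell$ and $w$, a root belongs to the set
$S_0$ of $O(1)$ tiles. So each term $m_i\lambda_i$ occurs for $O(\log^2(2n))$ tiles,
and the total cost is $\tO(\Lambda)$.
\end{proof}

\subsection{Algebraic Coefficients}

Consider a regular system, and put $t(\alpha)=\tau+\sum_{j\le i}n_j\log^+|\alpha_j|$
for $\alpha\in Z_i$. A single conjugate can be huge or very badly conditioned. The
next lemma shows that this does not happen on average.

\begin{lemma}\label{lem:height}
Let $G\in\ZZ[x_1,\dots,x_i]$ have degree at most $n_j$ in $x_j$ and norm
$2^{O(\tau)}$. Then
\[
\sum_{\alpha\in Z_i}t(\alpha)
+\sum_{\alpha\in Z_i,\ G(\alpha)\ne0}\log^+\frac1{|G(\alpha)|}=O(|Z_i|\tau).
\]
\end{lemma}

\begin{proof}
Let $h$ be the absolute logarithmic Weil height; see \cite[Chapter~1]{BG}. Both sums
run over Galois-stable sets, so they can only grow if $\log^+|\cdot|$ is replaced by
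$h$. Moreover, $h(1/G(\alpha))=h(G(\alpha))\le\log\|G\|+\sum_jn_jh(\alpha_j)$.

It remains to bound the average $E_j$ of $n_jh(\alpha_j)$ over $Z_i$. It does not
depend on $i\ge j$, since all fibers of $Z_i\to Z_j$ have the same size. By Gauss's
lemma, Landau's inequality and the product formula, the heights of the roots of
$F_j(\alpha,x)$ add up to at most $\tau+\sum_{l<j}n_lh(\alpha_l)$. Thus
$E_j\le\tau+\sum_{l<j}E_l$, and so $E_j\le2^{j-1}\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We prepare Corollary~\ref{cor:eval} for each $F_i$, for its reversal in $x_i$, for
their derivatives in $x_i$, and for the coefficients of $1$, $x_i$ and $x_i^{n_i}$ in
$F_i$. We then treat $i=1,\dots,r$ in turn.

\emph{Refinement.} Suppose that the disks for $\alpha\in Z_i$ are known. Let
$\kappa(\alpha)$ be the sum of $t(\alpha)$, the bit sizes of these $i$ disks, and the
numbers $\log^+|\partial_jF_j(\alpha)|^{-1}$ for $j\le i$. We claim that $\alpha$ can
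be computed to $\mu$ bits at cost $O^*(\mu+\kappa(\alpha))$.

Let $f=F_i(\alpha_1,\dots,\alpha_{i-1},x)$, and let $\sigma$ be the minimum of $1$
and the separation of its root $z=\alpha_i$. For $|x-z|\le\sigma/(100n_i)$ we have
$|f'/f-1/(x-z)|\le2n_i/\sigma$. It follows that $|f'(x)|\ge|f'(z)|/2$, and that a
Newton step replaces $4n_i|x-z|/\sigma$ by at most its square. Starting from the
center of the disk, we therefore need $O(\log\mu)$ steps with values of precision
$O(\mu+\kappa(\alpha))$. That precision is found by doubling.
Corollary~\ref{cor:eval} and induction on $i$ prove the claim.

\emph{Isolation.} For $\alpha\in Z_{i-1}$ write $F_i(\alpha,x)=\sum a_jx^j$. By
regularity, $a_{n_i}\ne0$, and one of $a_0,a_1$ is nonzero. Evaluating these three
coefficients with increasing precision, we find an integer $\tau_\alpha\ge t(\alpha)$
for which \eqref{eq:F} holds and
\[
\tau_\alpha=O\bigl(t(\alpha)+\log^+|a_{n_i}|^{-1}+\log^+\max(|a_0|,|a_1|)^{-1}\bigr).
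\]
We run \textsc{Isolate} on $F_i(\alpha,x)$ with this parameter. Let $\Lambda_\alpha$
be the corresponding value of $\Lambda$. Lemma~\ref{lem:height}, applied to the three
coefficients and to $\partial_iF_i$, gives
$\sum_\alpha\Lambda_\alpha=O(|Z_i|\tau)$.

A request of weight $\mu\ge\tau_\alpha$ costs $O^*(\mu)$ once $\alpha$ is known to
$O(\mu)$ bits. We store approximations of $\alpha$ for precisions that are powers of
two, so their total cost is $O^*(\Lambda_\alpha+\kappa(\alpha))$. The disks computed
at level $j$ have total size $\tO(|Z_j|\tau)$. Together with Lemma~\ref{lem:height},
this shows that $\kappa(\alpha)$ is $O^*(\tau)$ on average. The total cost is thus
$O^*(N)$, which is $O(N^{1+\eps})$ for small $\delta$.
\end{proof}

\section{Multiple Roots}\label{sec:mult}

Let $F\in\ZZ[x]$ and $N=n\tau$. After removing a power of $x$, we have $F(0)\ne0$.
Let $p=O(\tau)$ be the least prime that does not divide $F(0)\lc(F)$. A bar denotes
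reduction modulo $p$, and gcds are monic. Our aim is to find $D=\gcd(F,F')$ as a
polynomial over $\ZZ_p$.

Every $H\in\ZZ[x]$ with $p\nmid\lc(H)$ factors over $\ZZ_p$ as
\begin{equation}\label{eq:AB}
H=\lc(H)\,AB,\qquad A,B\text{ monic},\quad A(0)\text{ a unit},\quad
\bar B\text{ a power of }x .
\end{equation}
We maintain such an $H$ with short coefficients and with $D\mid A$, and we drive the
\emph{excess} $\deg A-\deg D$ down to zero. If the excess is $e$, most of the
spurious roots of $A$ become visible at $p$-adic precision a little above $N/e$. We
cannot afford that precision for all of $A$. But $D$ cancels from $F'/A$, so this
fraction has at most $e$ poles. We will recover it without lifting $A$.

\subsection{Polar Parts}

Call $P\in\ZZ_p[x]$ \emph{admissible} if it is monic and $P(0)$ is a unit. A
polynomial that is congruent modulo $p$ to a power of $x$ is invertible modulo every
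admissible $P$. A \emph{polar part of order at most $k$} is the class $\nu$, modulo
$\QQ_p[x]$, of a fraction $U/P$ with $U\in\QQ_p[x]$ and $P$ admissible of degree at
most $k$. It is \emph{explicit} if $U$ and $P$ are given integer polynomials.

Let $\nu(f)$ be the coefficient of $x^{-1}$ in the expansion of $fU/P$ at infinity.
Integrality and congruences of polar parts refer to all \emph{moments} $\nu(x^j)$.
Thus $\nu\equiv0\pmod{p^a}$ if and only if $p^a$ divides $U\rem P$. The following
lemma is proved in Appendix~\ref{app:sat}. Its ideals are ideals of $\ZZ_p[x]$.

\begin{lemma}\label{lem:sat}
Let $U/P$ be explicit, with $\deg U<\deg P$ and coefficients of $O(a)$ digits in base
$p$. Each of the following can be computed at cost $O^*(a\deg P)$.

(a) Polynomials $Q_1,Q_2$ such that $Q_jU\equiv p^aV_j\pmod P$, where
$(P,V_1,V_2)=(P,U):p^a$.

(b) An explicit polar part of order at most $k$ that is congruent to $U/P$ modulo
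$p^a$, provided that some polar part of order at most $k$ has this property.
\end{lemma}

\subsection{Amplifiers}\label{sec:amp}

Up to Lemma~\ref{lem:phase}, we fix $H$ as in \eqref{eq:AB} with $A\ne1$, and
$G\in\ZZ[x]$. The letters $n$ and $\tau$ now refer to them: $n=\deg H>\deg G$ and
$\|H\|,\|G\|\le2^\tau$, with $n=O(N)$ and $\tau\ge\log N$.

For $0\le j<n$ let $\omega_j$ be the quotient of $H$ by $x^{n-j}$. It has degree $j$
and leading coefficient $\lc(H)$. Let $\OO=\bigoplus\ZZ\omega_j$, viewed in
$\QQ[x]/(H)$, and let $|\theta|$ be the largest absolute value of a coordinate of
$\theta$ in this basis. For $\deg U<n$, write $H=\omega_jx^{n-j}+H_0$ and
$U=U_1x^{n-j}+U_0$ with $\deg H_0,\deg U_0<n-j$. Then
$\omega_jU\rem H=\omega_jU_0-U_1H_0$. Hence $\OO$ maps the integer polynomials of
degree less than $n$ to themselves, and
\begin{equation}\label{eq:norm}
\|\omega_jU\rem H\|\le2^\tau\|U\| .
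\end{equation}
Let $\langle\theta,U\rangle$ be the coefficient of $x^{-1}$ in $\theta U/H$. Then
$\langle\omega_j,U\rangle$ is the coefficient of $x^{n-1-j}$ in $U$. So $\OO$ is the
dual lattice of those integer polynomials. From
$\langle\theta\theta',U\rangle=\langle\theta,\theta'U\rangle$ we conclude that
\begin{equation}\label{eq:ring}
\OO\cdot\OO\subset\OO,\qquad|\theta\theta'|\le n2^\tau|\theta||\theta'| .
\end{equation}
Products and coordinates are thus integers of known size. We compute them modulo a
large power of $p$, where $\lc(H)$ is invertible.

We now construct elements that are bounded at the real place, and huge at the
$p$-adic roots of $A$. They are never computed exactly.

\begin{lemma}\label{lem:amp}
Let $\beta=O^*(\tau)$. There are $\Gamma_j\in\ZZ[1/p][x]$, for $0\le j\le O(\log N)$,
with the following properties.
\begin{enumerate}
\item[(a)] $p^{2^j}\Gamma_j$ is an integer polynomial, congruent modulo $p$ to a
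power of $x$.
\item[(b)] $\Gamma_j\rem B\in\ZZ_p[x]$.
\item[(c)] Modulo $H$, we have $\Gamma_j\in\OO[1/p]$ and $|\Gamma_j|\le1$.
\end{enumerate}
At cost $O^*(n\tau)$, one can compute their coordinates to $\beta$ bits, and arrange
that the remainder of $p^{2^j}\Gamma_j$ modulo $(P,p^a)$ costs
$O^*((a+\tau)\deg P)$.
\end{lemma}

\begin{proof}
Choose $\theta\in\OO$ with coordinates in $[0,p)$ and $\bar\theta=\bar B$. Put
$\Gamma_0=\theta/p$ and $\Gamma_{j+1}=\Gamma_j^2-r_j$. Here $r_j\in\OO$ is found by
squaring the current approximation of $\Gamma_j$ modulo $H$ and rounding the
coordinates to nearest integers. What is left, truncated, is the approximation of
$\Gamma_{j+1}$.

By \eqref{eq:ring}, each step loses $O(\tau)$ bits. So precision
$\beta+O(\tau\log N)$ suffices, and (c) holds. Parts (a) and (b) follow by induction.
Each $r_j$ is an integer polynomial of degree less than $n$ with coefficients of
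$O(\tau)$ bits. The last claim follows from the recurrence and
Corollary~\ref{cor:eval}(b) for the $r_j$.
\end{proof}

Let $b$ be the least power of $d$ with $b\ge\tau$, and let $t=p^b$. Put
$g_i=\Gamma_{\log(bd^i)}$ and $u_i=t^{d^i}g_i$. For an integer
$s=\sum_{i<v}s_id^i$ with digits $s_i<d$, write $g^s=\prod g_i^{s_i}$. Then
$t^sg^s=u^s$ is an integer polynomial. Let $2^{-\beta}\hat g_i$, with
$\hat g_i\in\OO$, be the approximation of $g_i$. The product $g^s$ has fewer than
$dv$ factors. By \eqref{eq:norm} and \eqref{eq:ring}, multiplication by $g^s$ modulo
$H$ therefore has real norm $2^{O^*(\tau)}$, and using the approximations instead
changes it by at most $2^{O^*(\tau)-\beta}$. We take $\beta=O^*(\tau)$ large enough
for the accuracies required below.

\subsection{Recovering a Polar Part}

Write $G/H=U_A/A+U_B/B$. The numerators lie in $\ZZ_p[x]$, because $\bar A$ and
$\bar B$ are coprime. We want to recover
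\[
\nu_*=u_0U_A/A .
\]
Its numerator is a unit multiple of $G$ modulo $A$, so its order is at most
$\deg A-\deg\gcd(A,G)$.

Fix $J\le n$, and view $\QQ_p/\ZZ_p=\ZZ[1/p]/\ZZ$ inside $\mathbb R/\ZZ$. The
\emph{$v$-table} of an integral polar part $\nu$ consists of the numbers
\[
\nu(\omega_jg^s)/t\bmod1\qquad(j<J,\ s<d^v),
\]
each given with real error $O(t^{-2})$. An entry takes only $O^*(\tau)$ bits,
although its denominator may be as large as $t^{d^v}$.

\begin{lemma}\label{lem:table}
(a) Let $\nu$ be explicit of order at most $J$, with coefficients below $t^{d^v}$.
Its $v$-table can be computed at cost $O^*(Jd^v\tau)$.

(b) The $v$-table of $\nu_*$ can be computed at cost $O^*((n+Jd^v)\tau)$.
\end{lemma}

\begin{proof}
If $Y=\sum_{l<M}\nu(x^l)x^{M-1-l}$ and $j+\deg f<M$, then $\nu(x^jf)$ is the
coefficient of $x^{M-1-j}$ in $Yf$. The values $\nu(\omega_jf)$ are obtained from the
values $\nu(x^jf)$ by convolution with the top $J$ coefficients of $H$.

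(a) We have $\nu(x^jg^s)/t=t^{-s-1}\nu(x^ju^s)$. Modulo $1$, we may reduce the
moments modulo $t^{d^v}$, and the $u_i$ modulo $t^{d^v}$ and the denominator of
$\nu$. Then $M=(dv+1)J$ suffices. Expand all coefficients in base $t$, and write $T$
for $t$. This turns $Y/t$ and the $u_i/t^{d^i}$ into Laurent polynomials in $T$ of
size $(d^v,O^*(\tau))$, with coefficients that are polynomials in $x$. The
coefficients of the required products are bounded by $t^{O(dv)}$. So only the powers
$T^{-1},\dots,T^{-O(dv)}$ matter for the value at $T=t$, modulo $1$ and up to an
error $t^{-3}$. Lemma~\ref{lem:KU}(b) gives these coefficients. The convolution
multiplies the error by at most $2^\tau\le t$.

(b) By Lemma~\ref{lem:amp}(b), the part $U_B/B$ contributes only $p$-adic integers.
Hence
\[
\nu_*(\omega_jg^s)/t\equiv\langle\omega_jg_0g^s,G\rangle\pmod{\ZZ_p}.
\]
The right side lies in $\ZZ[1/p]$, so it is enough to approximate it as a real
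number. For this it suffices to find the integers
$\langle\omega_j\hat g_0\hat g^s,G\rangle$, which have $O^*(\tau)$ bits. We compute
them modulo a power of $p$ of that size. Form $Y$ from the first $M=(dv+2)n$ moments
of $G/H$. We need $J$ consecutive coefficients of each $Y\hat g_0\hat g^s$. Write all
factors as polynomials in $T=x^J$ whose coefficients have degree less than $J$ in
$x$. Only $O(dv)$ powers of $T$ contribute, and Lemma~\ref{lem:KU}(b) applies with
$R=O^*(n/J)$.
\end{proof}

\begin{lemma}\label{lem:learn}
Let $a=bd^v$. Let $\nu$ be integral of order at most $k$, where
$J\ge2^{1+\log_da}k$. From the $v$-table of $\nu$, one can compute an explicit
$\tilde\nu\equiv\nu\pmod{p^a}$ of order at most $k$ at cost $O^*(Ja)$.
\end{lemma}

\begin{proof}
We use a recursion over all powers $a$ of $d$. For $a>b$ its input is the table. For
$a\le b$ its input consists of the first $J$ moments modulo $p^a$. A $0$-table yields
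the input for $a=b$: its entries are multiples of $1/t$, so rounding determines them,
and a series division undoes the convolution.

For $a=1$, Pad\'e approximation over $\FF_p$ recovers $\bar\nu$ from $2k$ moments.
Its reduced denominator has a nonzero constant term, and we take any lift.

Let $a>1$ and $a'=a/d$. Put $g=g_{v-1}$ if $a>b$, and $g=p^{-a'}$ otherwise. In both
cases $u=p^{a'}g$ is invertible modulo admissible polynomials. Start with
$\tilde\nu=0$. For $c=0,\dots,d-1$, suppose that $\tilde\nu\equiv\nu\pmod{p^{ca'}}$
has order at most $k$. Then
\[
\nu'=g^c(\nu-\tilde\nu)
\]
is integral of order at most $2k$. If $a>b$, its $(v-1)$-table is the block
$cd^{v-1}\le s<(c+1)d^{v-1}$ of the table of $\nu$, minus the same block for
$\tilde\nu$, which Lemma~\ref{lem:table}(a) provides. If $a\le b$, we subtract the
moments and divide by $p^{ca'}$. The recursive call returns
$\tilde\nu'\equiv\nu'\pmod{p^{a'}}$. Invert $u$ modulo $p^{a'}$ and the denominator
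of $\tilde\nu'$. Then
\[
\tilde\nu+p^{ca'}u^{-c}\tilde\nu'\equiv\nu\pmod{p^{(c+1)a'}} .
\]
Lemma~\ref{lem:sat}(b) brings the order of the left side back to at most $k$. The
result is the new $\tilde\nu$.

The recursion has bounded depth. So the errors in the tables stay $O(t^{-2})$, and by
the hypothesis the order bound $k$ never exceeds $J/2$. Apart from its $d$ recursive
calls, a call costs $O^*(Ja)$. Hence each level of the recursion costs $O^*(Ja)$ for
the initial value of $a$.
\end{proof}

\subsection{Reducing the Excess}

To turn $p$-adic information back into a short integer polynomial, we expand it with
respect to the $g^s$.

\begin{lemma}\label{lem:expand}
Let $P$ be admissible of degree at most $J$, and let $Q$ be given modulo
$(P,t^{d^v})$. At cost $O^*(Jd^v\tau)$ one can find combinations $c_s$ of
$\omega_0,\dots,\omega_{J-1}$, with integer coordinates in $[0,t)$, such that
$\Theta=\sum_{s<d^v}c_sg^s$ satisfies $t^{d^v-1}\Theta\equiv Q\pmod{(P,t^{d^v})}$.
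\end{lemma}

\begin{proof}
For $v=0$ this is a change of basis modulo $t$, done by series division. Let $v>0$
and $q=d^{v-1}$. For $c=d-1,\dots,0$, suppose that the current remainder $Q$ is
divisible by $t^{(d-1-c)q}$. Apply the lemma for $v-1$ to
$u_{v-1}^{-c}Q/t^{(d-1-c)q}$, with result $\Theta_c$. Then subtract from $Q$ the
polynomial
\[
t^{d^v-1}g_{v-1}^c\Theta_c=t^{(d-1-c)q}\,u_{v-1}^c\,t^{q-1}\Theta_c .
\]
The new remainder is divisible by $t^{(d-c)q}$. So
$\Theta=\sum_cg_{v-1}^c\Theta_c$ is as required. To evaluate $t^{q-1}\Theta_c$ modulo
$(P,t^{d^v})$, reduce the $u_i$, expand them in base $t$ as in
Lemma~\ref{lem:table}(a), and use Lemma~\ref{lem:KU}(a). Each level of the recursion
costs $O^*(Jd^v\tau)$.
\end{proof}

\begin{lemma}\label{lem:phase}
Let $e\ge1$ be an upper bound for $\deg A-\deg\gcd(A,G)$, and let $K\ge1$ satisfy
$Kn\tau\le N^2$. Put $J=2^{1+\lceil3/\delta\rceil}e$, and assume $n\ge J$. At cost
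$O^*(Kn\tau)$ one can compute $H^+\in\ZZ[x]$ of degree $O(n)$, with coefficients of
$O^*(\tau)$ bits and $p\nmid\lc(H^+)$, whose factor $A^+$ in \eqref{eq:AB} satisfies
\[
\gcd(A,G)\mid A^+,\qquad\deg A^+\le\min\bigl(\deg A,\ \deg\gcd(A,G)+e/K\bigr).
\]
\end{lemma}

\begin{proof}
Let $v$ be least with $L:=b(d^v-1)\ge2Kn\tau/e$. Then $bd^v\le N^3$ and
$Jbd^v=O^*(Kn\tau)$. Put $I=(A,G):p^L$.

\emph{The ideal $I$.} Multiplication by $G$ on $\ZZ_p[x]/(H)$, from the basis
$\omega_j$ to the monomial basis, has an integer matrix. By \eqref{eq:norm}, its
minors are at most $2^{2n\tau}$. So the torsion of its cokernel has at most
$2^{2n\tau}$ elements. The module $\ZZ_p[x]/(A,G)$ is a direct summand of this
cokernel. It is therefore isomorphic to
$\ZZ_p^{\deg\gcd(A,G)}\oplus\bigoplus\ZZ/p^{\kappa_i}$ with $\sum\kappa_i\le2n\tau$.
At most $e/K$ of the $\kappa_i$ exceed $L$. As $\ZZ_p[x]/I$ is isomorphic to $p^L$
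times this module, the generator of $\bar I\subset\FF_p[x]$ has degree at most
$\deg\gcd(A,G)+e/K$.

\emph{Generators.} By Lemmas~\ref{lem:table}(b) and~\ref{lem:learn}, compute
$\tilde\nu=U/P\equiv\nu_*\pmod{p^{L+b}}$ of order at most $e$. For an integral polar
part $\nu$, consider the $\FF_p[x]$-module
\[
\mathcal N(\nu)=\{Q\nu/p^L\bmod p\ :\ Q\in\ZZ_p[x],\ Q\nu\equiv0\bmod p^L\}.
\]
It depends only on $\nu$ modulo $p^{L+1}$, so
$\mathcal N(\tilde\nu)=\mathcal N(\nu_*)$. The latter consists of the fractions with
numerator in $\bar I$ and denominator $\bar A$. Lemma~\ref{lem:sat}(a) with $a=L$
gives $Q_1,Q_2$ such that the $Q_j\tilde\nu/p^L$ generate this module; if $P=1$, take
$Q_j=0$. Lemma~\ref{lem:expand} gives $\Theta_j$ with
$p^L\Theta_j\equiv Q_j\pmod{(P,p^{L+b})}$. Since $p^L\Theta_j$ is integral,
\[
\Theta_j\nu_*\equiv\Theta_j\tilde\nu\equiv Q_j\tilde\nu/p^L\pmod p .
\]

Put $H_j=\Theta_jG\rem H$, which lies in $\ZZ[1/p][x]$. It is $p$-integral modulo $A$
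by the last display, and modulo $B$ by Lemma~\ref{lem:amp}(b). Hence
$H_j\in\ZZ[x]$. The display also shows that $\bar I=(\bar A,\bar H_1,\bar H_2)$.

\emph{Computation.} The real bounds on $g^s$ and $c_s$ give
$\|H_j\|\le2^{O^*(\tau)}$. Replacing each $g_i$ by $2^{-\beta}\hat g_i$ changes the
coefficients of $H_j$ by less than $1/4$, so $H_j$ can be found by rounding. After
multiplication by $2^{\beta dv}$, this approximation is the integer polynomial
\[
\Bigl(\sum_s2^{\beta(dv-\sum s_i)}c_s\hat g^s\Bigr)G\rem H ,
\]
whose coefficients have $O^*(\tau)$ bits. We compute the sum by Lemma~\ref{lem:KU}(a)
with $T=x^J$, and then the remainder modulo a power of $p$.

Finally, apply the extended Euclidean algorithm in $\FF_p[1/x]$ to $x^{-n}\bar H$,
$x^{-n}\bar H_1$ and $x^{-n}\bar H_2$. The first has a nonzero constant term, and so
has their gcd. Lift the cofactors to $\ZZ[1/x]$, and multiply by a power of $x$. This
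gives a $\ZZ[x]$-combination $H^+$ of $H,H_1,H_2$ with $p\nmid\lc(H^+)$ such that
$\bar A^+$ generates $\bar I$. The polynomial $\gcd(A,G)$ divides $H^+$, and its roots
are units, so it divides $A^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Let $\eps\le1/2$ and $K=2\lceil N^{\eps/2}\rceil$. Start with $H=F$ and the bound
$e=\deg F$ on the excess. A \emph{round} applies Lemma~\ref{lem:phase} with $G=F'$,
and then to the result with $G=F$. Before each call we multiply $H$ by a power of $x$
to meet the conditions on its degree; this does not change $A$. If $A=1$ at some
point, the excess is zero and we stop.

Both calls preserve $D\mid A$ and do not increase $\deg A$, so the hypothesis on $e$
holds in both. The first call yields $\gcd(A,F')$ times a factor of degree at most
$e/K$. The gcd of this product with $F$ has degree at most $\deg D+e/K$. So after the
second call the excess is at most $\lfloor2e/K\rfloor$, and this is the new $e$.

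After at most $1+2/\eps$ rounds we have $e=0$, that is, $A=D$. Each round multiplies
the degree by a constant and the bit size by $O(d^c)$. If $\delta$ is a small enough
multiple of $\eps^2$, the hypothesis $Kn\tau\le N^2$ of the lemma always holds, and
the total cost is $O(N^{1+\eps})$.

We return to the parameters $n,\tau$ of $F$. If $R$ is the primitive square-free part
of $F$, then $W=(F/R)R'$, so $W\in\ZZ[x]$. For each root $z$, the coefficients of
$F/(x-z)$ are at most $\|F\|$, as one sees by dividing from the top if $|z|\le1$ and
from the bottom otherwise. So the coefficients of $W$ are at most $n2^\tau$. We lift
the factor $A=D$ of $H$ to $O(\tau)$ digits and obtain $W=F'-(F/D)D'$ exactly. We
treat $F^*$ in the same way.

By Corollary~\ref{cor:eval}, a request of weight $\mu$ now costs $O^*(\mu)$. In view
of Theorem~\ref{thm:values}, it remains to show that $\Lambda=\tO(n\tau)$. Let
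$R_m\in\ZZ[x]$ be the primitive square-free polynomial whose roots are the roots of
$F$ of multiplicity $m$. Its resultant with $F^{(m)}/m!\in\ZZ[x]$ is a nonzero
integer, and $|F^{(m)}(z)/m!|\le n^m2^\tau\max(1,|z|)^n$. With $\operatorname{Mea}$
denoting the Mahler measure, it follows that
\[
\sum_{i:\,m_i=m}\lambda_i\le(\tau+m\log n)\deg R_m+n\log\operatorname{Mea}(R_m).
\]
Multiply by $m$ and sum. Since
$\prod_m\operatorname{Mea}(R_m)^m\le\operatorname{Mea}(F)\le2^\tau$, we get
$\sum m_i\lambda_i\le2n\tau+(\log n)\sum m_i^2$. This is $\tO(n\tau)$ by
Lemma~\ref{lem:tiles}.
\end{proof}

\section{Conclusion}

Roots can be isolated deterministically in time almost linear in the input size. We
proved this for square-free polynomials with algebraic coefficients, and for
arbitrary integer polynomials.

Two stronger statements are not proved here. We do not replace the factor $N^\eps$ by
a polylogarithmic one. For square-free inputs, Theorem~\ref{thm:values} reduces this
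to a softly linear version of Corollary~\ref{cor:eval}(a). Nor do we treat multiple
roots and algebraic coefficients at the same time. We make no claim that the
algorithms are practical, since the constants grow quickly as $\eps$ decreases.

\appendix
\section{Appendix}

\subsection{Proofs for Section~\ref{sec:eval}}\label{app:eval}

\begin{proof}[Proof of Lemma~\ref{lem:KU}]
The results have exponents in $[-R',R']$, where $R'=(dv+1)R$, and coefficients of
$O^*(\beta)$ bits. Put $M=2R'+1$. It suffices to compute them modulo $O^*(\beta)$
primes $q>M$. A sieve finds such primes at cost $O^*(R+\beta)$. Fix $q$, and evaluate
all $X_i$ modulo $q$ at $T=1,\dots,M$.

(a) By interpolation, it suffices to evaluate $f$ at $M$ points of $\FF_q^v$. Lift
the coefficients and the points to $[0,q)$. The integer values are at most
$N^{O(dv)}$, so they are determined by their residues modulo all primes $\pi$ up to a
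bound $O(dv\log N)$. For each pair $(q,\pi)$ we tabulate the lifted polynomial on all
of $\FF_\pi^v$, one variable at a time. This takes $O(dv\log N)^{v+1}=O^*(d^v)$
operations. A value then costs $O^*(1)$, by table lookups and Chinese remaindering.
The tables depend only on $f$ and on an upper bound for $R$. We keep this bound a
power of two and rebuild the tables when a query exceeds it, which happens
$O(\log N)$ times.

(b) Let $\Omega=\prod_{a\le M}(T-a)$. By Lagrange's formula, the wanted coefficient
equals $\sum_ac_a\prod_iX_i(a)^{s_i}$ modulo $q$. Here $c_a$ is
$a^{R'}X_0(a)/\Omega'(a)$ times the coefficient of $T^{j+R'}$ in $\Omega/(T-a)$. That
coefficient is the value at $a$ of the quotient of $\Omega$ by $T^{j+R'+1}$. So all
$c_a$ are found by multipoint evaluation. Lift everything to $[0,q)$, and compute the
integer sums modulo each $\pi$ as follows. Add each weight $c_a$ to the entry
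$(X_1(a),\dots,X_v(a))\bmod\pi$ of an array indexed by $\FF_\pi^v$. Then apply the
matrix $(y^l)_{l<d,\,y\in\FF_\pi}$ along each of the $v$ axes. This costs
$O^*(R+d^v)$ for each pair $(q,\pi)$.

A further variable $x$ is removed by the Kronecker substitution $x=2^{O^*(\beta)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eval}]
Write the exponents of $G$ in base $d$. This expresses $G$ as a polynomial $f$, of
degree less than $d$ in each variable, in the powers $x_j^{d^i}$ with $d^i\le n_j$.
The number $v$ of these powers satisfies $d^v=O^*(n_1\cdots n_r)$. Prepare
Lemma~\ref{lem:KU}(a) for $f$ with $\beta=O(\tau)$. A dyadic rational, expanded in
base $2^\beta$, is a value of a Laurent polynomial. Hence $f$ can be evaluated
exactly at dyadic rationals of $\mu\ge\tau$ bits at cost $O^*(\mu)$. By Kronecker
substitution, it can be evaluated at polynomials of degree $k\ge1$ with such
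coefficients at cost $O^*(k\mu)$.

For (a), compute the $\xi_j^{d^i}$ to $O(\mu')$ bits by repeated squaring. This
suffices because the gradient of $f$ near that point is $2^{O(\mu')}$. Treat the
imaginary unit as an indeterminate. For (b), compute the $x^{d^i}$ modulo $(P,p^a)$,
evaluate $f$ at their integer lifts, and reduce.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sat}}\label{app:sat}

We may assume $\deg P\ge1$. The ring $\mathcal S=\ZZ_p[x]/(P^2)$ has no $p$-torsion,
and $p$ lies in its Jacobson radical. Let the pair $\mathbf f\in\mathcal S^2$
generate an ideal $I\ni P$. We compute, reading $\mathbf f$ only modulo $p^a$, a
$2\times2$ matrix $M$ such that $M\mathbf f/p^a$ generates $I:p^a$.

Let $a=1$. Lift the matrix of the extended Euclidean algorithm modulo $p$. The lift
$M_0$ is invertible over $\mathcal S$, and $M_0\mathbf f=(f,pg)$. We claim that
$I:p=(f,g)$, so that $M=\operatorname{diag}(p,1)M_0$ works. One inclusion is clear.
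For the other, take representatives in $\ZZ_p[x]$. Since $P\in(f,pg,P^2)$, there is
an $E\equiv1\pmod P$ with $EP\in(f,pg)$. In particular $\bar f\ne0$. If
$ph\in(f,pg,P^2)$, then $pEh=c_1f+c_2pg$ for some $c_1,c_2$. So $p\mid c_1$ and
$Eh\in(f,g)$. As $E$ is a unit of $\mathcal S$, the claim follows.

For $a>1$, compute $M'$ for $\mathbf f$ and $a'=\lfloor a/2\rfloor$, and then $M''$
for $M'\mathbf f/p^{a'}$ and $a-a'$. Return $M''M'$ reduced modulo $p^{a+1}$. This
reduction changes $M\mathbf f/p^a$ by elements of $pI$, which is harmless by
Nakayama's lemma. The total cost is $O^*(a\deg P)$.

(a) Take $\mathbf f=(P,U)$, and let $Q_1,Q_2$ be the second column of $M$.

(b) Let $I'=(P,p^a):U$ be the annihilator of $U/P$ modulo $p^a$. We claim that
$I'=(P,Q_1,Q_2)$. Both sides depend only on $U$ modulo $p^a$, so we may assume that
$U$ and $P$ are coprime over $\QQ_p$. Clearly $P,Q_1,Q_2\in I'$. If
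$QU\equiv p^aV\pmod P$, then $V\equiv c_1V_1+c_2V_2\pmod P$ by (a). Hence
$Q\equiv c_1Q_1+c_2Q_2\pmod P$, which proves the claim.

The Euclidean algorithm modulo $p$ now gives $Q\in I'$ of degree less than $2\deg P$
such that $\bar Q$ is the monic generator of $\bar I'$. It divides $\bar P$. It has
degree at most $k$, because $I'$ contains the denominator of every polar part
congruent to $U/P$. The monic polynomial $Q+P^2$ reduces to
$\bar Q\cdot(1+\bar P^2/\bar Q)$, and the second factor is coprime to $\bar P$. Lift
this factorization to $P_0P_1$ modulo $p^a$. Then $P_1$ is invertible modulo
$(P,p^a)$, so $P_0\in I'$. Moreover, $P_0$ is admissible of degree at most $k$. If
$U_0$ is the quotient of $P_0U$ by $P$, then $U_0/P_0\equiv U/P\pmod{p^a}$. \qed

\end{document}
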